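# Bohr–Sommerfeld periods and canonical theta functions on maximally degenerate Calabi–Yau manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Tyurin's conjecture on theta functions over the field of formal Laurent series: for a polarized maximal degeneration of Calabi–Yau manifolds of any dimension, the sections of each power of the polarization have a canonical basis. On a model whose special fibre is a union of toric varieties, the holomorphic volume form singles out one local section for each Bohr–Sommerfeld fibre. These sections define period functionals, and the theta functions are the dual basis.

We then show that this basis is independent of the model, that it is valuatively independent, and that it recovers the theta functions of Gross, Hacking and Siebert on their Calabi–Yau families.

## 1. Introduction and main results

Baier, Florentino, Mourão and Nunes [BFMN] showed that, when the Kähler polarization of a toric manifold degenerates to the real one, the monomial sections converge to distributions on the Bohr–Sommerfeld fibres. On abelian varieties the classical theta functions do the same [BMN]. In both cases a group action selects the basis. Tyurin [Ty] conjectured that a Calabi–Yau manifold near a large complex structure limit also has a distinguished basis of sections, attached to the Bohr–Sommerfeld fibres of its Strominger–Yau–Zaslow fibration; see [GS2] and the introduction of [GHS]. We construct such a basis, using the holomorphic volume form in place of the missing group.

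Let $K=\mathbb C((t))$ and $O=\mathbb C[[t]]$. Let $(X,L)$ be a smooth, geometrically connected, polarized variety of dimension $n\ge1$ over $K$, obtained from an algebraic family over a curve, with a nowhere vanishing $n$-form $\Omega$. We assume that $X$ has semistable reduction, which a finite base change achieves. We also assume that the degeneration is *maximal*, meaning that the essential skeleton $\mathrm{Sk}(X)$ has dimension $n$. Put $R=\bigoplus_k R_k$, where $R_k=H^0(X,L^k)$. The results are as follows.

**1.** On a toric model of $(X,L)$, the monomials of the special fibre have essentially unique local lifts adapted to $\Omega$ (Theorem 1.1).

**2.** The resulting charts are related by wall-crossing transformations. Thus the wall functions, which are the input of the Gross–Siebert construction, can be read off from the variety (Theorem 1.2).

**3.** The periods defined by these lifts give a basis of each $R_k$ which, up to scalars, depends only on $(X,L)$. This is the main result (Theorem 1.3).

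**4.** On the families of [GHS], this basis consists of their theta functions (Theorem 1.4).

### 1.1. Quantization of a toric model

We normalize $\Omega$ as in Section 2.1 and allow base changes $t\mapsto t^{1/d}$. A *minimal model* is a finitely generated graded $O$-subalgebra $\mathcal R\subset R$ such that $\mathcal R[1/t]=R$, the ring $\mathcal R/t$ is reduced, and $\Omega$ generates the relative dualizing sheaf of $\mathcal X=\operatorname{Proj}\mathcal R$.

The model is *toric* if $\mathcal R/t$ has a homogeneous basis consisting of $1$ and "monomials" $z^m$, $m\in M$, with two properties:

- each product of two monomials is a scalar multiple, possibly zero, of a monomial;
- each minimal prime is spanned by monomials.

We write $|m|>0$ for the degree of $z^m$, and $M_k=\{m:|m|=k\}$.

The components of the special fibre $X_0$ are then toric varieties, possibly non-normal. Their moment polytopes $\sigma$ form a polyhedral complex $\Pi$. Let $T_\sigma\subset X_0$ be the torus of $\sigma$, and $\Lambda_\sigma$ its character lattice. Each $m\in M$ lies *over* the rational point $p=m/|m|$ of $\Pi$. Let $U_p=\{z^m\neq0\}\subset X_0$, and let $\mathcal O_p$ be the ring of functions on the formal completion of $\mathcal X$ along $U_p$. A *lift* of $z^m$ is an element of $s\cdot(1+t\mathcal O_p)$, where $s\in\mathcal R_{|m|}$ is any section reducing to $z^m$.

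Triangulations of $\Pi$ are always rational and refine the cells. Their $n$-simplices are *chambers*, and their $(n-1)$-simplices are *walls*.

**Definition.** A *Bohr–Sommerfeld frame* is a family of lifts $(\zeta_m)_{m\in M}$ such that, for every $N$, there is a triangulation with the following two properties.

**(F1)** If $m,m'$ lie over one closed simplex and $z^mz^{m'}=cz^{m+m'}$, then $\zeta_m\zeta_{m'}\equiv c\,\zeta_{m+m'}\pmod{t^N}$.

Given (F1), each chamber $\mathfrak u\subset\sigma$ defines functions $w^e=\zeta_{m+e}/\zeta_m$ on the formal torus along $T_\sigma$. Here $e\in\Lambda_\sigma$, and $m,m+e$ lie over $\mathfrak u$. These functions are well defined modulo $t^N$, up to factors in $\mathbb C^*$. Write $\operatorname{dlog}w=\bigwedge_i \operatorname{dlog}w^{e_i}$ for a basis $(e_i)$ of $\Lambda_\sigma$.

**(F2)** For each chamber, $\Omega\equiv c_{\mathfrak u}\operatorname{dlog}w\pmod{t^N}$ with $c_{\mathfrak u}\in O^*$.

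The name comes from the following picture. For a toric Kähler form in the coordinates $w$, condition (F2) makes the tori $|w|=\mathrm{const}$ special Lagrangian. By (F1), $\zeta_m$ is a monomial, hence covariantly constant on the torus with action $m/|m|$.

**Theorem 1.1.** *Every toric model has a Bohr–Sommerfeld frame. Any two frames satisfy $\zeta'_m=c_m\zeta_m$ for constants $c_m\in O^*$.*

**Theorem 1.2.** *Fix $N$ and a corresponding triangulation. Let two chambers meet along a wall $\mathfrak p$. Let $w_1,\dots,w_{n-1}$ be their common coordinates tangent to $\mathfrak p$. The following hold modulo $t^N$.*

*(i) If $\mathfrak p$ is interior to a maximal cell, the remaining coordinates $x,x'$ of the two chambers, with the same exponent, satisfy $x'=x\,f_{\mathfrak p}(w_1,\dots,w_{n-1})$. Here $f_{\mathfrak p}\equiv1 \pmod t$.*

*(ii) If $\mathfrak p$ lies in an $(n-1)$-cell, the remaining inward coordinates $x,y$ extend across the corresponding double locus and satisfy $xy=f_{\mathfrak p}(w_1,\dots,w_{n-1})$. Here $f_{\mathfrak p}\equiv0\pmod t$.*

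For a top form on the formal torus along $T_\sigma$, let $\operatorname{Res}_\sigma$ be the constant term of its coefficient with respect to $\operatorname{dlog}w$. This is the algebraic version of integration over the vanishing torus. For $m\in M_k$ over a point of $\sigma$, define the *Bohr–Sommerfeld period*

$$\lambda_m(s)=\frac{\operatorname{Res}_\sigma(s\,\zeta_m^{-1}\,\Omega)}{\operatorname{Res}_\sigma\Omega},\qquad s\in\mathcal R_k. \tag{1.1}$$

It does not depend on $\sigma$, by Lemma 3.1. Modulo $t$ it extracts the coefficient of $z^m$, as does pairing with the distribution $\delta^m$ of [BFMN]. Hence there is a unique $O$-basis $(\theta_m)_{m\in M_k}$ of $\mathcal R_k$ such that

$$\lambda_m(\theta_{m'})=\delta_{mm'}. \tag{1.2}$$

We call its elements *theta functions*.

### 1.2. Canonical theta functions

**Theorem 1.3.** *After a finite base change, $(X,L)$ has a toric model. The set of lines spanned by the $\theta_m$ does not depend on the toric model, and each line is defined over $K$. Thus for every $k\geq1$ there is a canonical decomposition*

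$$H^0(X,L^k)=\bigoplus_{m\in M_k}K\,\theta_m .$$

*It is preserved by automorphisms of $(X,L)$ and is compatible with replacing $L$ by a power. For every $x\in\mathrm{Sk}(X)$, with valuation $v_x$, and all $a_m\in K$,*

$$v_x\Big(\sum_m a_m\theta_m\Big)=\min_m\big(\operatorname{ord}a_m+v_x(\theta_m)\big). \tag{1.3}$$

By (1.3), the tropicalization of a section depends only on the orders of its coefficients, as for the tropical amoebas of [BFMN].

**Theorem 1.4.** *Let $\mathcal X$ be a projective family over $O$ constructed in [GHS] from a compatible system of consistent wall structures on a compact oriented pseudomanifold without boundary. Then Theorem 1.1 holds for $\mathcal X$. The monomials of its chambers form a Bohr–Sommerfeld frame, and (1.2) gives the theta functions of [GHS].*

In particular, by [GHS, §6], we recover the classical theta functions on Mumford degenerations of abelian varieties.

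The closest earlier results are of two kinds.

Canonical theta functions are known on varieties that are *constructed*, from a wall structure [GS1, GHS] or as mirrors [KY, GS3]. A strong form of Tyurin's conjecture for surfaces is announced in [GS2]. The authors of [GHS] note that they have no general characterization of their functions apart from the construction. Theorem 1.4 supplies one in the Calabi–Yau case.

For a *given* degeneration, Blum and Liu [BL] proved that bases satisfying (1.3) exist, and Li [Li] used them to prove the metric SYZ conjecture. Such bases are not unique, and [BL] leaves the choice of a preferred one open. We use both their theorem and their multi-Rees construction. The extension of [BFMN] in [HHK] assumes a given toric degeneration and does not address independence of it.

The proof of Theorem 1.1 integrates each Fourier mode along lines in the direction of its exponent. This device comes from Fukaya [Fu] and Chan–Leung–Ma [CLM], who use it to produce deformations of complex structures. Residues on tori were used for related purposes in [KS, RS].

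**Remark 1.5.** The $\theta_m$ are formal in $t$. We do not prove that they converge, and we make no claim about Ricci-flat metrics. Our toric models need not be toroidal at the deepest strata, unlike the toric degenerations of [GS1].

**Remark 1.6.** Algebraicity of the family is used only to quote [BL] in all degrees. For an arbitrary semistable maximal degeneration over $K$, Theorem 1.3 holds after replacing $L$ by a power.

## 2. Preliminaries and notation

### 2.1. The essential skeleton

Let $\mathcal Y$ be a projective semistable model of $X$. Scale $\Omega$ so that it is a section of $\omega_{\mathcal Y/O}$ which does not vanish identically on $\mathcal Y_0$. Then $\Omega\wedge dt/t$ has at most a simple pole along every divisor over $\mathcal Y$.

The skeleton $\mathrm{Sk}(X)$ is the subcomplex of the dual complex of $\mathcal Y_0$ spanned by the components on which $\Omega$ does not vanish [KS, MN]. Its points are monomial valuations $v_x$ with $v_x(t)=1$. Its set $V$ of rational points consists of the normalized divisorial valuations along which $\Omega\wedge dt/t$ has a pole. Let $V_N\subset V$ consist of the valuations with values in $\frac1N\mathbb Z$. This set is finite, and maximality gives

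$$|V_N|\ge cN^n,\qquad c>0. \tag{2.1}$$

Fix a nonzero rational section $s_0$ of $L$, and set $v_x(s)=v_x(s/s_0^k)$ for $s\in R_k$.

**Theorem 2.1** (Blum–Liu [BL, Theorem 1.3 and the discussion following it]). *Each $R_k$, $k\ge1$, has a basis $(s_m)_{m\in M_k}$ such that*

$$v_x\Big(\sum a_ms_m\Big)=\min_m\big(\operatorname{ord}a_m+v_x(s_m)\big)\quad\text{for all }x\in \mathrm{Sk}(X),\ a_m\in K. \tag{2.2}$$

We fix these bases. Lemma 2.4 will identify their index set with that of Section 1.1.

The valuation $v_x$ extends uniquely after base change, by

$$v_x\Big(\sum_{0\le i<d}f_it^{i/d}\Big)=\min_i\big(v_x(f_i)+i/d\big).$$

Indeed, the initial form of $t$ is a unit times a product of distinct variables, so adjoining its $d$-th root to the associated graded ring gives a domain. Thus the skeleton is unchanged by base change, and (2.2) holds for Puiseux series $a_m$. After a base change we often rename the uniformizer $t$ and rescale the valuations.

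### 2.2. Minimal models and norms

A *skeletal norm* is a function

$$\chi(s)=\min_j\big(v_{x_j}(s)+a_jk\big),\qquad s\in R_k,$$

given by finitely many $x_j\in V$ and $a_j\in\mathbb Q$. By (2.2), the basis $(s_m)$ is orthogonal for $\chi$. So $\chi$ is determined by the numbers $\chi(m):=\chi(s_m)$. Convex combinations of norms are formed on these numbers, keeping the basis orthogonal.

After a base change making all the $v_{x_j}$ and $a_j$ integral, put $\mathcal R_\chi=\{\chi\ge0\}$ and $R_\chi=\mathcal R_\chi/t$. The ring $R_\chi$ is reduced. Its positive-degree part has as a basis the classes $\bar s_m$ of $t^{-\chi(m)}s_m$.

If no $x_j$ is redundant, the $x_j$ correspond to the minimal primes of $R_\chi$. The prime of $x_j$ is spanned by the $\bar s_m$ with $m$ outside

$$C_j=\{m:\chi(m)=v_{x_j}(s_m)+a_j|m|\}.$$

We call the $C_j$ the *supports* of $R_\chi$, and write $A_{C_j}$ for the corresponding quotient domains. Each support contains an element that lies in no other.

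Every minimal model has the form $\mathcal R_\chi$. It is normal, because its generic fibre is normal and its special fibre is reduced. It is therefore defined by the orders along the components of the special fibre, and these components lie in $V$.

We use two standard results.

**(FG)** Let $\mathcal Z$ be regular and projective over $O$, let $H\ge 0$ be an ample $\mathbb Q$-divisor, and let $(\mathcal Z,H+\Delta_i)$ be klt with $\Delta_i\ge0$ rational. Then the multisection ring of the divisors $K_{\mathcal Z}+H+\Delta_i$ is finitely generated ([BCHM, Corollary 1.1.9]; over $O$, [LM]).

**(DN)** Let $W$ be flat over a regular local scheme with parameters $u_i$, in characteristic zero. If $(W,\{\prod u_i=0\})$ is log canonical, then the closed fibre is *demi-normal*: reduced, $S_2$, and at worst nodal in codimension one [Ko, Theorem 4.54].

The next proposition is a version of the multi-Rees construction in [BL]. Let $\chi_0,\chi_1$ be skeletal norms with integral data, and put

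$$B=O[u_0,u_1]/(u_0u_1-t),\qquad \tilde s_m=u_0^{-\chi_0(m)}u_1^{-\chi_1(m)}s_m,\qquad A=B\oplus\bigoplus_mB\tilde s_m .$$

By (2.2), $A$ is a subalgebra of $R[u_1^{\pm1}]$.

**Proposition 2.2.** *(i) $A$ is finitely generated over $B$, and $A/(u_0,u_1)$ is demi-normal.*

*(ii) $\mathcal R_{\chi_0}$ is a minimal model with demi-normal special fibre $X_0$. The form $\Omega$ generates the relative canonical sheaf on the smooth locus of $\operatorname{Proj}A\to\operatorname{Spec}B$.*

*(iii) For rational $0<\alpha<1$, the norm $\chi_\alpha=(1-\alpha)\chi_0+\alpha\chi_1$ is skeletal, and $R_{\chi_\alpha}=A/(u_0,u_1)$.*

*Proof.* The algebra $A$ is graded by $(k,a)\in\mathbb N\times\mathbb Z$, with pieces

$$u_1^{-a}\{s\in R_k:\chi_0(s)\ge0,\ \chi_1(s)\ge a\}.$$

Choose a regular projective model $\mathcal Z$, with normal crossing special fibre, on which all the $x_j$ of both norms are divisors. The normalized orders of $s\in R_k$ along two components of $\mathcal Z_0$ differ by $O(k)$, by Izumi's inequality [BFJ, §6]. So, for a suitable integer $C$, the pieces with $|a|>Ck$ arise from the others by multiplication by $u_0$ or $u_1$.

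Cut the cone $|a|\le Ck$ into rational cones on which the pieces are $H^0(\mathcal Z,D(k,a))$ with $D$ linear. Along components other than the $x_j$, we take the coefficients of $D$ so large that increasing them changes nothing. The divisor $Z=\operatorname{div}\Omega\sim K_{\mathcal Z}$ is effective and supported on those other components. We may therefore replace the two generators $D_i$ of a cone by

$$D_i+NZ\sim N(K_{\mathcal Z}+D_i/N).$$

The $D_i$ are ample on the generic fibre. For large $N$ we can thus write $D_i/N\sim_{\mathbb Q}H+\Delta_i$ as in (FG). A graded domain with a finitely generated Veronese subring of finite index is finitely generated. Hence $A$ is finitely generated.

Setting $u_1=1$ shows that $\mathcal R_{\chi_0}$ is finitely generated. The components of $X_0$ are among the $x_j$, so $\Omega$ generates the dualizing sheaf of $\mathcal X$. By Section 2.1, $(\mathcal X,X_0)$ is log canonical, and (DN) applies.

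Since $A$ is free over $B$, no divisor of $\operatorname{Proj}A$ or of $W=\operatorname{Spec}A$ lies over the origin. Away from the origin, these families are pulled back from the models of $\chi_0$ and $\chi_1$. This proves (ii).

The scheme $W$ is normal, since $A$ is cut out of $R[u_1^{\pm1}]$ by valuations. By the preceding paragraph, the form

$$\Omega\wedge\operatorname{dlog}t\wedge\operatorname{dlog}s_0\wedge\operatorname{dlog}u_1$$

has divisor $-\{u_0u_1=0\}$ on $W$. It has at most simple poles along all divisors over $\mathcal Y\times\mathbb P^1\times\mathbb P^1$, and these include all divisors over $W$. So $(W,\{u_0u_1=0\})$ is log canonical, and (DN) gives (i).

Finally, the substitution $u_0=t^{1-\alpha}$, $u_1=t^\alpha$ turns $A$ into $\{\chi_\alpha\ge0\}$. By (i) and (ii) this is a minimal model, which proves (iii). ∎

### 2.3. Toric models

For a cell $\tau$, write $U_\tau$ and $\mathcal O_\tau$ for $U_p$ and $\mathcal O_p$, with $p$ in the relative interior of $\tau$.

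**Lemma 2.3.** *For a toric model the following hold.*

*(i) $X_0$ is $S_2$. The maximal cells containing a point $p$ are connected through $(n-1)$-cells containing $p$.*

*(ii) On each $T_\sigma$, the form $\Omega$ reduces to a nonzero multiple of $\operatorname{dlog}z$.*

*(iii) Each $(n-1)$-cell $\rho$ lies in exactly two maximal cells. In monomial coordinates,*

$$U_\rho=\operatorname{Spec}\mathbb C[z_1^{\pm1},\dots,z_{n-1}^{\pm1}][x,y]/(xy).$$

*Proof.* Part (i) follows from Proposition 2.2, since the connected $S_2$ scheme $U_p$ is connected in codimension one.

Consider $\Omega$ on the normalization of a component. It has no zeros, and it has simple poles exactly along the conductor, which lies in the toric boundary. It therefore equals $cz^e\operatorname{dlog}z$ with $\operatorname{div}z^e\ge0$. Hence $e=0$ and the conductor is the whole boundary.

So $X_0$ is nodal along every orbit of codimension one, and the residues on the two branches cancel. If both branches belonged to one component, its normalization would contain a toric divisor covering the orbit twice. The deck transformation would be a translation, which preserves the residue. This is impossible. There are thus two components, each smooth along the orbit, which gives (iii). ∎

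By Proposition 2.2(i) with $\chi_1=\chi_0$, the ring $\mathcal R/t$ is seminormal. So $M_k$ consists of all $p\in\Pi$ such that $kp$ belongs to the lattice of the smallest cell containing $p$. These are the Bohr–Sommerfeld fibres of level $k$ of the moment map $X_0\to\Pi$.

**Lemma 2.4.** *On a toric model, the $\bar s_m$ are the monomials, up to order and scalars.*

*Proof.* Let $Y$ be a component, with valuation $y$ and support $C$. Let $\nu$ be a toric divisorial valuation of $Y$. Choose a log resolution of the model such that $\nu$ is a divisor on the strict transform $Y'$ of $Y$.

The form $\operatorname{dlog}z$ has a pole along this divisor. By adjunction, the divisor is therefore a component of $Y'\cap E$, where $E$ is another pole of $\Omega\wedge dt/t$. The edge from $Y'$ to $E$ lies in $\mathrm{Sk}(X)$. Along it, a function $f$ with $v_y(f)=0$ has value $\varepsilon\,\nu(f|_Y)$ for small $\varepsilon$. By (2.2), the basis $(\bar s_m)_{m\in C\cap M_k}$ is adapted to the filtration defined by $\nu$.

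The monomial basis is also adapted to this filtration, so the sums of $\nu$ over the two bases agree. Hence $\sum_m\nu(\bar s_m)$ is linear in $\nu$. Each term is concave in $\nu$, and so each is linear. Thus $\bar s_m|_Y$ is a monomial for $m\in C$.

It follows that every monomial occurs in exactly one $\bar s_m$. Counting dimensions finishes the proof. ∎

## 3. Quantization

In this section we fix a toric model. We use only Lemma 2.3 and the fact that $\Omega$ generates the relative dualizing sheaf along the $U_\rho$.

### 3.1. Residues

The residue $\operatorname{Res}_\sigma$ does not depend on the lifts of the torus coordinates. Indeed, it vanishes on exact forms, and changing the lifts changes $\operatorname{dlog}w$ by an exact form.

**Lemma 3.1.** *For $\varphi\in\mathcal O_p$, the ratio $\langle\varphi\rangle=\operatorname{Res}_\sigma(\varphi\Omega)/\operatorname{Res}_\sigma\Omega$ is the same for all maximal cells $\sigma\ni p$.*

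*Proof.* By Lemma 2.3(i), it suffices to compare the two cells adjacent to an $(n-1)$-cell $\rho$. Lift the coordinates of $U_\rho$ to $w=(w_1,\dots,w_{n-1})$, $x$ and $y$. Every element of $\mathcal O_\rho$ is uniquely a $t$-adically convergent sum

$$a_0(w)+\sum_{i>0}a_i(w)x^i+\sum_{j>0}b_j(w)y^j. \tag{3.1}$$

If $xy=h(w)+t^N(xa+yb)$, replace $x,y$ by $x-t^Nb$ and $y-t^Na$. Iterating, we arrive at $xy=h(w)$.

The dualizing sheaf is then generated by a form $\omega_0$ equal to $\operatorname{dlog}w\wedge\operatorname{dlog}x$ on one torus and to $-\operatorname{dlog}w\wedge\operatorname{dlog}y$ on the other. Orient both tori by $\omega_0$. On either torus, the residue of (3.1) times $\omega_0$ is the constant term of $a_0$. Apply this to $\varphi\Omega$ and to $\Omega$. ∎

### 3.2. Bohr–Sommerfeld frames

For a function $\varphi$ on $T_\sigma$, let $\varphi_e\in\mathbb Cz^e$ be its term of exponent $e$. We begin with two observations.

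First, elements of $1+t\mathcal O_p$ have unique roots in $1+t\mathcal O_p$. Suppose we are given a triangulation and a lift of one monomial over each vertex. Taking products and roots extends these lifts uniquely to a family satisfying (F1) exactly. In particular, a family satisfying (F1) modulo $t^N$ is congruent modulo $t^N$ to one satisfying it exactly.

Second, let $N\geq 1$, let $\zeta$ satisfy (F1) modulo $t^{N+1}$, and let $\zeta'\equiv\zeta\pmod{t^N}$. Then $\zeta'$ satisfies (F1) modulo $t^{N+1}$ if and only if

$$\zeta'_m\equiv\zeta_m\big(1+t^N|m|f(p)\big),\qquad p=m/|m|,\quad f(p)\in\mathcal O_p/t, \tag{3.2}$$

where $p\mapsto f(p)|_{T_\sigma}$ is affine on each closed simplex in each $\sigma$. In that case $w^e$ is multiplied by $1+t^N\partial_ef$, where $\partial_e$ is the derivative with respect to $p$ in the direction $e$. Therefore

$$\operatorname{dlog}w'\equiv\Big(1+t^N\sum_{e\neq0}\partial_ef_e\Big)\operatorname{dlog}w\pmod{t^{N+1}}. \tag{3.3}$$

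***Proof of Theorem 1.1.*** For $p\in\sigma$ and $0\ne e\in\Lambda_\sigma$, put

$$T_e(p)=\max\{r\ge0:p+re\in\sigma\}.$$

This function is continuous on $\sigma$.

*Uniqueness.* Suppose that two frames agree modulo $t^N$. On a common triangulation they are related by (3.2). By (F2) and (3.3), $\partial_ef_e=0$ for $e\ne0$. So $f_e$ is constant on the segments of $\sigma$ parallel to $e$.

At the endpoint $q=p+T_e(p)e$, the monomial $z^e$ has a pole on $U_q$. Hence $f_e(q)=0$, and so $f_e=0$. Thus $f(p)$ is constant on each component of the connected scheme $U_p$, which means $f(p)\in\mathbb C$.

Multiplying $\zeta'_m$ by $\exp(-t^N|m|f(p))$ gives a frame that agrees with $\zeta$ modulo $t^{N+1}$. Induction proves uniqueness.

*Existence.* We construct families satisfying (F1) exactly and (F2) modulo $t^N$, each congruent to the next modulo $t^N$. Their limit is a frame. For $N=1$, use the first observation and Lemma 2.3(ii).

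Given the $N$-th family, write on each chamber

$$\Omega\equiv c_{\mathfrak u}(1+t^Ng_{\mathfrak u})\operatorname{dlog}w\pmod{t^{N+1}},$$

where $g_{\mathfrak u}$ is a Laurent polynomial without constant term. By (3.3), we must solve $\partial_ef_e=g_{\mathfrak u,e}$ with $f$ as in (3.2).

*Step 1: $g_e$ does not jump across walls parallel to $e$.* Let $\mathfrak p$ be such a wall, possibly lying in an $(n-1)$-cell. We can write $w^e=\zeta_{m+e}/\zeta_m$ with $m$ and $m+e$ over the relative interior of $\mathfrak p$. In the case of an $(n-1)$-cell this uses Lemma 2.3(iii). So $w^e$ is a unit of $\mathcal O_p$, for $p$ interior to $\mathfrak p$, and it is shared by both adjacent chambers. In either chamber,

$$t^Ng_{\mathfrak u,e}\equiv w^e\langle w^{-e}\rangle\pmod{t^{N+1}}.$$

The assertion follows from Lemma 3.1.

*Step 2: integration.* Regard $g_e$ as a piecewise constant function on $\sigma$. For generic $p\in\sigma$, put

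$$f_e(p)=-\int_0^{T_e(p)}g_e(p+re)\,dr,\qquad f_0=0. \tag{3.4}$$

Only finitely many $f_e$ are nonzero. They are affine on the open chambers of a finer rational triangulation, and $\partial_ef_e=g_e$.

We check continuity at a generic point $p$ of a new wall. If the wall is transverse to $e$, the line through $p$ is generic and continuity is clear. If the wall is parallel to $e$, the line through $p$ meets the old $(n-2)$-skeleton and the old transverse walls in finitely many points. By Step 1, $g_e$ is locally constant near all its other points in $\sigma$. Dominated convergence gives continuity at $p$.

A piecewise affine function on a polytope that is continuous across all interior walls extends continuously to the whole polytope. So $f_e$ is continuous on $\sigma$.

The same limit computes $f_e$ on a facet $\rho$ parallel to $e$. By Step 1, the two maximal cells adjacent to $\rho$ give the same function on $\rho$.

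*Step 3: regularity.* Let $p\in\Pi$ be rational. The sums $\sum_ef_e(p)$, one for each $\sigma\ni p$, define a rational function $f(p)$ on $U_p$ which is regular on the tori.

Let $\rho\ni p$ be a facet of $\sigma$. If $e$ points out of $\sigma$ across $\rho$, then $T_e(p)=0$. Since $|f_e|\le CT_e$, this gives $f_e(p)=0$. So $f(p)$ has no pole along the orbit of $\rho$. By Step 2, its restrictions to that orbit from the two sides agree.

Thus $f(p)$ is regular outside codimension two. Since $X_0$ is $S_2$, we get $f(p)\in\mathcal O_p/t$.

Now (3.2) defines a family satisfying (F1) and (F2) modulo $t^{N+1}$. The first observation makes (F1) exact and completes the induction. ∎

### 3.3. Wall crossing

***Proof of Theorem 1.2.*** We work modulo $t^N$. Suppose that $(w,x)$ and $(w,x')$ lift the same torus coordinates and have proportional logarithmic volume forms. Then $x\partial_x\log(x'/x)$ is constant. It has no constant term, so it vanishes, and $x'/x$ depends only on $w$. This proves (i).

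For (ii), take the normal form $xy=h(w)$ of Lemma 3.1, with $w$ the frame coordinates along $\mathfrak p$. Write $\Omega/\omega_0$ as in (3.1). The $a_i$ and $b_j$ with $i,j>0$ are divisible by $t$. The term $a_0$ is constant, because (F2) gives $\langle w^e\rangle=0$ for $e\ne0$. Put

$$\varphi=a_0^{-1}\Big(\sum_{i>0}\frac{a_ix^i}{i}-\sum_{j>0}\frac{b_jy^j}{j}\Big),$$

and replace $x,y$ by $xe^{\varphi}$ and $ye^{-\varphi}$. This preserves $xy=h(w)$ and makes $\Omega=a_0\omega_0$. By the first paragraph, the frame coordinates differ from the new $x,y$ by units depending only on $w$. ∎

## 4. Canonical theta functions

### 4.1. A toric model

**Proposition 4.1.** *Some skeletal norm defines a toric model.*

*Proof.* Enumerate $V=\{x_1,x_2,\dots\}$ with $x_1\in V_1$, and write $v_i(m)=v_{x_i}(s_m)$. Let $S\subset V$ be finite. By Proposition 2.2, any convex combination $\chi$ of its valuations with positive rational weights is skeletal.

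Every term $a\,s_{m''}$ of $s_ms_{m'}$ satisfies

$$\operatorname{ord}a+v_i(m'')\ge v_i(m)+v_i(m').$$

It survives in $R_\chi$ exactly when equality holds for all $x_i\in S$. So $R^S:=R_\chi$ does not depend on the weights.

For $S\subset S'$, the ring $R^{S'}$ is an iterated associated graded ring of $R^S$, with the same basis. This has two consequences.

(a) Each support $C'$ of $R^{S'}$ lies in a support $C$ of $R^S$. Otherwise, choosing an element of $C'$ outside each $C$ would give a product that vanishes in $R^S$ but not in $R^{S'}$.

(b) Basis elements of $C'$ that are algebraically independent in $A_{C'}$ are also independent in $A_C$. Indeed, the initial part of a relation in $A_C$ is a relation in $A_{C'}$.

Write $R^{(r)}$ for $R^{\{x_1,\dots,x_r\}}$. It is graded by

$$\pi_r(m)=\big(|m|,\,v_2(m)-v_1(m),\dots,v_r(m)-v_1(m)\big).$$

Define the *rank* of a support $C$ of $R^{(r)}$ as the dimension of the span of $\pi_r(C)$. It is at most $\dim A_C=n+1$.

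Let $C'\subset C$ be a support of $R^{(r+1)}$. By (b), $A_C$ is algebraic over $n+1$ elements of $C'$. So $\pi_r(C')$ and $\pi_r(C)$ have the same span, and the rank of $C'$ is at least that of $C$.

We claim that, for some $r$, all supports have rank $n+1$. Suppose not. By König's lemma there are supports $C_1\supset C_2\supset\cdots$ of $R^{(1)},R^{(2)},\dots$ whose rank equals a constant $d+1\le n$ for $r\ge r_0$.

Put $\pi=\pi_{r_0}$. For $r\ge r_0$, let $\Gamma_r$ be the group generated by the differences $\pi(m)-\pi(m')$ with $m,m'\in C_r$ of equal degree. The $\Gamma_r$ are decreasing lattices of full rank in a fixed $d$-dimensional rational space $E$. Since the rank is constant, each $x_i$ determines a unique $\ell_i\in E^*$ such that

$$v_i(m)-v_i(m')=v_1(m)-v_1(m')+\ell_i\big(\pi(m)-\pi(m')\big) \tag{4.1}$$

for all $m,m'\in C_r$ of equal degree and all $r\ge\max(i,r_0)$. The forms $\ell_1=0,\ell_2,\dots,\ell_{r_0}$ span $E^*$ affinely.

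*Step 1: the map $x_i\mapsto\ell_i$ is injective.* Suppose that $\ell_i=\ell_j$. Then, for some $a$, the norms $v=v_{x_i}$ and $v'=v_{x_j}+a\deg$ agree on $C_r$ for large $r$. Choose basis elements $b=(b_0,\dots,b_n)$ that are algebraically independent in $A_{C_r}$, and scale them so that $v=v'=0$ on them. By (b), they are independent in $R_v$ and in $R_\chi$, where $\chi=(v+v')/2$.

Let $s$ be a basis element scaled so that $v(s)=0$, and suppose that $v'(s)>0$. In the domain $R_v$, the element $s$ is algebraic over $b$. So there are complex polynomials $P_l$, with $P_0\neq0$, such that

$$F=P_0(b)+G,\qquad G=\sum_{l>0}P_l(b)s^l,$$

is homogeneous and $v(F)>0$. We also have $v'(F)\ge0$, $v(G)\ge0$ and $v'(G)>0$. By (2.2), both $\chi(F)$ and $\chi(G)$ are positive. Hence $\chi(P_0(b))>0$, which contradicts independence in $R_\chi$.

So $v'\le v$ on the basis. By symmetry $v=v'$, and $x_i=x_j$.

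*Step 2: denominators.* If $x_i\in V_N$, then (4.1) gives $\ell_i\in\frac1N\Gamma_r^*$ for large $r$.

Conversely, let $\ell\in\frac1N\Gamma_r^*$ be interior to the convex hull of $\ell_1,\dots,\ell_r$. Write it as a convex combination with positive rational weights, and let $\chi$ be the same combination of the $v_i$. The support $C_r$ belongs to a component $x_j\in V$ of this model. On $C_r$, the difference $v_j-\chi$ is a multiple of the degree. So (4.1) holds for $v_j$ and $\ell$ on all of $C_r$, and in particular $\ell_j=\ell$.

We show that $x_j\in V_N$. Write a rational function on $X$ as $s/s'$ with $s,s'\in R_k$. Multiply both by a high power of a basis element that lies in $C_r$ and in no other support. The minimum defining $\chi$ is then attained at $x_j$ for both sections. Their terms of least $v_j$-value are therefore indexed by $C_r$. By (4.1), $v_{x_j}(s/s')\in\frac1N\mathbb Z$.

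*Step 3: counting.* Let $Q\subset E^*_{\mathbb R}$ be the interior of the convex hull of all the $\ell_i$, and let $\Gamma^*=\bigcup_r\Gamma_r^*$. By Step 2, the set $Q\cap\frac1N\Gamma^*$ is finite for every $N$. It is nonempty for large $N$. Hence $\Gamma^*$ is discrete, and so it is a lattice.

The set $Q$ is bounded. Otherwise it would contain a half-infinite cylinder, and hence infinitely many points of $\frac1N\Gamma^*$ for large $N$. Steps 1 and 2 now give

$$|V_N|\le\big|\overline Q\cap\tfrac1N\Gamma^*\big|=O(N^d).$$

Since $d<n$, this contradicts (2.1). The claim follows.

Fix $r$ as in the claim, and fix a norm $\chi$ with $R_\chi=R^{(r)}$. Each $A_C$ is a domain of dimension $n+1$ with a grading of rank $n+1$, so its weight spaces have dimension at most one. Thus $\pi_r$ is injective on each support.

Choose $r'\geq r$ such that the components of the model of $\chi$ are among $x_1,\dots,x_{r'}$. Then $\pi_{r'}(m)$ determines which supports of $R^{(r)}$ contain $m$. So $\pi_{r'}$ is injective on $M$. All weight spaces of $R^{(r')}$ have dimension at most one, and the corresponding model is toric. ∎

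### 4.2. Change of model

By Lemma 2.4, the periods of all toric models are indexed by the same set $M$.

**Proposition 4.2.** *Let $\chi_0$ be toric, let $\chi_1$ be any skeletal norm, and let $0<\alpha<1$ be rational. Then $\chi_\alpha$ is toric. For each $m$, the periods $\lambda_m$ of $\chi_0$ and of $\chi_\alpha$ are proportional.*

*Proof.* After a base change, scale the $s_m$ so that $\chi_0(m)=0$, and put $z^m=\bar s_m$ and $\psi(m)=\chi_1(m)$. With $A$ as in Proposition 2.2,

$$A/u_0=\mathbb C[u_1]\oplus\bigoplus_m\mathbb C[u_1]\,u_1^{-\psi(m)}z^m .$$

Hence $\psi$ is superadditive on each cell. In $A/(u_0,u_1)$, the product of two monomials is nonzero exactly when they lie over a common cell and $\psi$ is additive on them. This ring is reduced, so $\psi(m)=|m|\psi(p)$ for a function $\psi$ on $\Pi$ that is concave on each cell. It follows that $\chi_\alpha$ is toric, and that its complex is the subdivision of $\Pi$ into the domains where $\psi$ is affine. From now on, triangulations refine this subdivision.

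Let $\widetilde{\mathcal O}_p$ be the $u_0$-adic completion of the degree-zero part of $A[1/\tilde s_m]$, for $m$ over $p$. For large $j$, the ratio $\tilde s_{jm+e}/\tilde s_m^{\,j}$ reduces to a multiple of $u_1^{-\partial_e\psi(p)}z^e$, where the derivative is one-sided. Therefore

$$\widetilde{\mathcal O}_p/u_0=\operatorname{span}\{u_1^bz^e:\ z^e\in\mathcal O_p/t,\ \ b+\partial_e\psi(p)\ge0\}. \tag{4.2}$$

For $p$ inside a chamber, $\widetilde{\mathcal O}_p$ is a formal torus over $\widehat B=\mathbb C[u_1][[u_0]]$. By Proposition 2.2(ii), $\Omega$ generates its top forms. Let $\mathbb G_m$ act with weights $1,-1$ on $u_0,u_1$, and trivially on $R$.

We claim that the existence proof of Theorem 1.1 can be run modulo powers of $u_0$, with lifts

$$\tilde\zeta_m=\tilde s_m\gamma_m,\qquad \gamma_m\in1+u_0\widetilde{\mathcal O}_p\ \text{ invariant}.$$

Setting $u_1=1$ then returns the construction for $\chi_0$.

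Products and roots preserve this form of the lifts, because $\psi$ is affine on simplices. The ratio $\Omega/\operatorname{dlog}w$ is invariant. Modulo $u_0$ it is constant, by Lemma 2.3(ii). At the $N$-th step its error term is therefore $u_0^Nu_1^Ng_{\mathfrak u}$, with $g_{\mathfrak u}$ as in Section 3.2. By (4.2),

$$g_{\mathfrak u,e}\ne0\ \Longrightarrow\ \partial_e\psi\ge-N\ \text{ on the interior of }\mathfrak u. \tag{4.3}$$

To carry out the correction (3.2), we need only check that $u_1^Nf(p)$ lies in (4.2), where $f$ is given by (3.4).

Suppose that $f_e(p)\neq0$ on a cell $\sigma$. For generic $p'\in\sigma$ near $p$, the integral (3.4) is bounded away from zero. So there is $r_0>0$, independent of $p'$, such that $p'+re$ lies inside a chamber with $g_e\ne0$ for some $r\ge r_0$. By (4.3) and concavity,

$$\psi(p'+r_0e)-\psi(p')\ge-Nr_0.$$

Letting $p'\to p$ and using concavity again gives $\partial_e\psi(p)\ge-N$. This proves the claim.

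Now substitute $u_0=t^{1-\alpha}$ and $u_1=t^\alpha$, where $0\le\alpha<1$. This substitution is continuous, and it turns $\tilde\zeta$ into a Bohr–Sommerfeld frame for $\chi_\alpha$. It also commutes with residues.

The period of $\tilde s_{m'}$ with respect to $\tilde\zeta_m$ is an element of $\widehat B$ with the same weight as $u_1^{\psi(m)-\psi(m')}$. It therefore equals $u_1^{\psi(m)-\psi(m')}a_{mm'}(t)$ for some $a_{mm'}\in K$. Since $\tilde s_{m'}=u_1^{-\psi(m')}s_{m'}$, we obtain

$$\lambda_m^{\chi_\alpha}(s_{m'})=t^{\alpha\psi(m)}a_{mm'}(t)=t^{\alpha\psi(m)}\lambda_m^{\chi_0}(s_{m'})$$

for all $m'$ of degree $|m|$. ∎

***Proof of Theorem 1.3.*** A toric model exists by Proposition 4.1. By Theorem 1.1, the lines spanned by its theta functions do not depend on the frame. They are also unchanged by base change.

Let $\chi_0$ and $\chi_1$ both be toric. Proposition 4.2, applied from each end, shows that they give the same lines as $\chi_{1/2}$. This proves independence of the model.

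The Galois group of $K(t^{1/d})/K$ preserves $\mathcal R_\chi$ and $\Omega$, and multiplies each monomial by a root of unity. By uniqueness of frames it preserves each line. The lines are therefore defined over $K$.

An automorphism of $(X,L)$ multiplies $\Omega$ by a unit of $O$. It takes toric models to toric models and frames to frames, so it permutes the lines. A Veronese subring of a toric model is again a toric model, with the restricted frame. This gives compatibility with powers of $L$.

For (1.3), let $x\in V$, let $\chi_0$ be toric, and take $\chi_1=v_x$. By Proposition 4.2, suitable multiples of the $\theta_m$ form a basis of $\mathcal R_{\chi_\alpha}$ in each positive degree. So the $\theta_m$ are orthogonal for $\chi_\alpha$ for every rational $\alpha<1$. For a fixed section $s$, we have $\chi_\alpha(s)\to v_x(s)$ as $\alpha\to1$. This proves (1.3) on $V$. Both sides are continuous in $x$, so it holds on all of $\mathrm{Sk}(X)$. ∎

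### 4.3. Relation to theta functions from wall structures

***Proof of Theorem 1.4.*** We recall the construction in [GHS, §§2–4]. The special fibre is an $S_2$ union of toric varieties. Modulo $t^N$ and outside codimension two, the family is glued from one torus for each chamber and from charts $xy=f_{\mathfrak p}$ along the $(n-1)$-cells.

Crossing a wall multiplies monomials by powers of a function of the tangent coordinates. It fixes the monomials lying over the wall, and it preserves $\operatorname{dlog}z$. Using the orientation, these forms glue to a generator $\Omega$ of the relative dualizing sheaf. So the properties used in Section 3 hold, and Theorem 1.1 applies.

Let $m$ lie over $p$. The chambers containing $p$ are connected through walls containing $p$, so their monomials $z^m$ glue. They define a section along $U_p$ outside codimension two, which extends by the $S_2$ property and flatness. As $N$ varies we obtain a lift $\zeta_m$. Conditions (F1) and (F2) hold on any triangulation of the chambers, so $\zeta$ is a Bohr–Sommerfeld frame.

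For this frame, $\lambda_m(s)$ is the coefficient of $z^m$ in the expansion of $s$ on a chamber $\mathfrak u\ni p$. The theta function $\vartheta_{m'}$ of [GHS] expands as the sum of the final monomials of broken lines with asymptotic monomial $z^{m'}$, ending at a generic point of the cone over $\mathfrak u$.

Suppose that such a line has final exponent $m$. Traced backwards, its last segment runs in the direction $m$. It stays inside the convex cone over $\mathfrak u$ and meets no wall. The line therefore has no bends, its coefficient is $1$, and $m'=m$.

Hence $\lambda_m(\vartheta_{m'})=\delta_{mm'}$, which is (1.2). ∎
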